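# Categorical resolutions from alterations: coherent algebras and arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuznetsov–Lunts and De Deyn constructed strongly geometric categorical resolutions of schemes and filtered schemes in characteristic zero. We construct them for every coherent sheaf of noncommutative algebras. Over a perfect field of characteristic $p$, we show that a proper scheme, or a coherent algebra on it, has a proper resolution of this kind if and only if one explicit K-theory class vanishes. This class is always killed by a power of $p$. In particular, every scheme acquires a strongly geometric resolution after a trivial nilpotent thickening. The key step is that $D^b(\operatorname{coh}X)$ is homotopically finitely presented over every perfect field, which answers a question of Efimov.

## 1. Introduction

Throughout, $k$ is a perfect field of characteristic exponent $p$, so $p=1$ in characteristic zero. Schemes are separated and of finite type over $k$. Smooth varieties may be disconnected.

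A *coherent algebra* on $X$ is an $\mathcal O_X$-algebra $\mathcal A$, not necessarily commutative, that is coherent as a module. We write $\operatorname{Perf}(\mathcal A)\subset D^b(\mathcal A)\subset D(\mathcal A)$ for the dg categories of perfect, bounded coherent and quasi-coherent complexes of right modules.

As in [KL, DD1], a *categorical resolution* of $\mathcal A$ is a smooth dg category $C$ with an adjunction
$$\pi^*:D(\mathcal A)\rightleftarrows D(C):\pi_*$$
such that $\pi^*$ is fully faithful, $\pi_*$ preserves direct sums, and $\pi_*(\operatorname{Perf}C)\subset D^b(\mathcal A)$. We call it:

- *proper* if $C$ is proper;
- *strongly geometric* if $\operatorname{Perf}C$ has a semiorthogonal decomposition into categories $\operatorname{Perf}(Y_i)$, with $Y_i$ smooth varieties;
- *localizing* if $\pi_*:\operatorname{Perf}C\to D^b(\mathcal A)$ is, up to direct summands, the quotient by a subcategory generated by one object.

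### Previous results

In characteristic zero, Kuznetsov and Lunts [KL] proved that every scheme has a strongly geometric resolution, proper if the scheme is proper. Efimov [Ef1] showed that it can be chosen localizing. De Deyn [DD1] extended the existence theorem to finite length filtered schemes, using only projective resolutions of singularities. Filtered schemes correspond to particular coherent algebras, the Auslander algebras [DD1, §6.2].

Other noncommutative results cover finite-dimensional algebras [Or], noncommutative curves [BDG] and certain orders on surfaces [FIOS]. De Deyn [DD2] recently resolved orders in characteristic zero by Azumaya algebras on stacks, leaving their geometric realizability to future work.

In positive characteristic, Lunts [Lu] proved that $D^b(\operatorname{coh}X)$ is smooth. This gives a categorical resolution, but it is never proper when $X$ is singular. The constructions of [KL, DD1] need resolution of singularities, which [CP] provides in dimension at most three. (The preprint arXiv:2608.20066 addresses higher dimensions. I have not checked it and do not use it.) Efimov [Ef1, Introduction] asked whether the characteristic zero hypothesis can be dropped from his theorems.

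### New results

**Theorem A.** *Let $\mathcal A$ be a coherent algebra on a scheme $X$. There is a power $n$ of $p$ such that $\mathcal A[\varepsilon]/(\varepsilon^n)$ has a strongly geometric, localizing categorical resolution. If $X$ is proper, the resolution is proper, and $\operatorname{Perf}(\mathcal A[\varepsilon]/(\varepsilon^n))$ embeds fully faithfully in the derived category of a smooth projective variety.*

*In particular, in characteristic zero these conclusions hold for $\mathcal A$ itself.*

This contains the main theorem of [DD1] and extends it to all coherent algebras, including all orders.

We also determine when no thickening is needed. Fix a proper morphism $X\to S$. The two cases of interest are $S=X$, and $S=\operatorname{Spec}k$ when $X$ is proper. Put $\mathcal A^e=\mathcal A^{op}\boxtimes\mathcal A$. Let $\mathcal T_S\subset D^b(\mathcal A^e)$ consist of the complexes supported on $X\times_SX$. It contains the diagonal bimodule $\delta=\Delta_*\mathcal A$.

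Let $Y$ be a smooth variety, proper over $S$. Take $W'\in D^b(\mathcal A^{op}_{X\times_SY})$ and $W\in D^b(\mathcal A_{Y\times_SX})$, where subscripts denote ordinary pullback of the algebra. Their convolution, formed on $X\times Y\times X$, is
$$W'*W=\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*W'\otimes\mathrm{pr}_{23}^*W)\in\mathcal T_S .$$
Let $H_S\subset K_0(\mathcal T_S)$ be generated by all such convolutions, and define
$$o_S(\mathcal A)=[\delta]\in K_0(\mathcal T_S)/H_S .$$
For example, $o_X(\mathcal O_X)$ is the class of $\mathcal O_X$ in $G_0(X)$ modulo proper pushforwards from smooth varieties.

**Theorem B.**

1. *If $o_S(\mathcal A)=0$, then $\mathcal A$ has a strongly geometric, localizing resolution. It is proper if $S$ is proper.*
2. *If $X$ is proper, then $\mathcal A$ has a proper strongly geometric resolution if and only if $o_{\operatorname{Spec}k}(\mathcal A)=0$.*
3. *The class $o_S(\mathcal A)$ is killed by a power of $p$.*

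**Corollary C.** *In any characteristic, a scheme $X$ has a strongly geometric, localizing resolution, proper if $X$ is proper, in each of the following cases.*

1. *Every integral closed subscheme of $X$ has a smooth alteration of degree prime to $p$.*
2. *There is a proper morphism $f:Y\to X$, with $Y$ smooth, such that the cone of $\mathcal O_X\to Rf_*\mathcal O_Y$ is supported in dimension at most three.*
3. *$X$ is proper and is stratified by varieties that have smooth compactifications. This includes every proper fourfold, and every normal proper fivefold, that is birational to a smooth proper variety.*
4. *$k$ is algebraically closed, $X$ is proper, and a connected solvable linear group acts on $X$ with finitely many orbits, as for spherical varieties. Here the resolution can be chosen to have a full exceptional collection.*

A dg category is *homotopically finitely presented* (hfp) if it is compact in the ∞-category $\mathrm{Cat}$ of small dg categories up to Morita equivalence. The results above rest on the following theorem, proved in [Ef1] for $\mathcal A=\mathcal O_X$ in characteristic zero.

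**Theorem D.** *For every coherent algebra over a perfect field, $D^b(\mathcal A)$ is hfp.*

I do not prove that the obstruction always vanishes in positive characteristic. Also, unlike those of [KL, DD1], the resolutions constructed here need not be birational.

**Sources of ideas.** Efimov [Ef2] announced a dg analogue of Wall's finiteness obstruction, giving a criterion for an hfp category to have a smooth compactification. Section 4 proves a version of that principle with supports, which we need for non-proper $X$. The principle is his, and the proof uses Mather's mapping torus trick [Ma]. The matrix algebra in Lemma 3 is a variant of constructions in [KL, Ef1, BDG].

## 2. Preliminaries

Functors are derived and dg enhanced. For small categories, "generates" means "generates as a thick subcategory". We use the following results.

**(T1)** Let $\mathcal U\subset\mathcal T$ be a strictly full triangulated subcategory that generates $\mathcal T$. An object of $\mathcal T$ lies in $\mathcal U$ if and only if its class lies in the image of $K_0(\mathcal U)$ [Th, Thm. 2.1].

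**(T2)** Every closed subset of $X$ is the support of a perfect complex. A thick tensor ideal of $\operatorname{Perf}X$ containing an object of full support is all of $\operatorname{Perf}X$ [Th, §3].

**(F1)** Every object of $\mathrm{Cat}$ is a filtered colimit of hfp ones. Smooth proper categories are hfp. A dg algebra $B$ is compact among dg algebras if and only if $\operatorname{Perf}B$ is hfp. If $D$ is smooth, then $\operatorname{Fun}(D,D')$ is a full subcategory of the category $D^{op}\otimes D'$ of perfect bimodules [TV, §2].

**(F2)** The quotient of an hfp category by one object is hfp [Ef1, Prop. 2.8].

**(F3)** A smooth category with a semiorthogonal decomposition into two hfp categories is hfp. Indeed, its gluing bimodule $M$ is perfect [LS, Thm. 3.24]. A functor out of the gluing consists of two functors $F_1,F_2$ and a bimodule map $M\to\operatorname{Hom}(F_1-,F_2-)$. These data commute with filtered colimits in the target.

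**(A1)** Every integral scheme has an alteration that is open in a smooth projective variety [dJ, Thm. 4.1].

**(A2)** For each prime $\ell\ne p$, every integral scheme has a smooth quasi-projective alteration of degree prime to $\ell$ (Gabber; [IT, Thm. 2.1]).

Grothendieck duality $\mathbb D=R\mathcal Hom_{\mathcal O_X}(-,\omega_X^\bullet)$ gives an equivalence $D^b(\mathcal A)^{op}\simeq D^b(\mathcal A^{op})$. It commutes with proper pushforwards and external products. For the next lemma, compare [Lu] for schemes and [ELS] for affine $X$.

**Lemma 1.**

1. *$D^b(\mathcal A)$ is generated by one object.*
2. *External product gives an equivalence $D^b(\mathcal A_1)\otimes D^b(\mathcal A_2)\simeq D^b(\mathcal A_1\boxtimes\mathcal A_2)$.*
3. *There is a natural equivalence $\operatorname{RHom}(\delta,\mathbb DF\boxtimes G)\simeq\operatorname{RHom}(F,G)$. In particular, $D^b(\mathcal A)$ is smooth.*

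*Proof.* On some nonempty affine open $U\subset X$, the algebra $\mathcal A$ has a nilpotent ideal whose quotient $\bar{\mathcal A}$ is Azumaya over a smooth $k$-algebra, possibly zero. To see this, spread out the semisimple quotient of a generic fibre. Its centre is generically smooth because $k$ is perfect.

The algebra $\bar{\mathcal A}$ has finite global dimension, so it generates $D^b(\mathcal A|_U)$. This category is the quotient of $D^b(\mathcal A)$ by the subcategory generated by modules on $Z=X\setminus U$. Noetherian induction proves (1).

Similarly, $\bar{\mathcal A}_1\boxtimes\bar{\mathcal A}_2$ has finite global dimension, and so generates on $U_1\times U_2$. By induction, external products generate on $Z_1\times X_2$ and $X_1\times Z_2$. Hence they generate $D^b(\mathcal A_1\boxtimes\mathcal A_2)$. Full faithfulness in (2) is the Künneth formula. On affines it follows from degreewise finite free resolutions, and in general from finite Čech covers.

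For (3), use $\mathbb DF\boxtimes G=\mathbb D(F\boxtimes\mathbb DG)$ and
$$\delta\otimes_{\mathcal A^e}(F\boxtimes\mathbb DG)=\Delta_*(F\otimes_{\mathcal A}\mathbb DG).$$
Adjunction gives
$$\operatorname{RHom}(\delta,\mathbb DF\boxtimes G)=\operatorname{RHom}_X(F\otimes_{\mathcal A}\mathbb DG,\omega_X^\bullet)=\operatorname{RHom}_{\mathcal A}(F,G).$$
By (2), the diagonal bimodule is therefore corepresentable, hence perfect. ∎

## 3. Proof of Theorem D

**Lemma 2.** *Let $D\in\mathrm{Cat}$ be smooth. The endofunctors of $D$ that factor through an hfp category form a thick subcategory of $\operatorname{Fun}(D,D)$.*

*Proof.* Write $D=\operatorname{colim}D_\alpha$ as a filtered colimit of hfp categories. The endofunctors in question form the essential image of
$$\operatorname{colim}\operatorname{Fun}(D,D_\alpha)\to\operatorname{Fun}(D,D).$$
This functor is fully faithful by (F1), since $\operatorname{colim}(D^{op}\otimes D_\alpha)=D^{op}\otimes D$. Its source is stable and idempotent complete, so its image is thick. ∎

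Call a coherent algebra $\mathcal A$ *good* if $D^b(\mathcal A)$ is hfp. Ideals are two-sided and coherent.

**Lemma 3.**

1. *If $IJ=0$, and $\mathcal A/I$ and $\mathcal A/J$ are good, then $\mathcal A$ is good. In particular, nilpotent extensions of good algebras are good.*
2. *Let $\mathcal A\subset\mathcal B$, and let $I\subset\mathcal A$ be an ideal of $\mathcal B$. If $\mathcal A/I$ and $\mathcal B$ are good, then $\mathcal A$ is good.*

*Proof.* In case (1), put $\mathcal B=\mathcal A/J$. In both cases $I$ is an $\mathcal A$–$\mathcal B$-bimodule and $I\to\mathcal B$ is a bimodule map. Matrix multiplication therefore defines a coherent algebra
$$\mathcal E=\begin{pmatrix}\mathcal A&I\\ \mathcal B&\mathcal B\end{pmatrix}.$$

Let $e$ be the lower diagonal idempotent. Then $e\mathcal E$ is a free left $\mathcal B$-module of rank two, and
$$\mathcal Ee\otimes^L_{\mathcal B}e\mathcal E=\mathcal Ee\mathcal E,\qquad \mathcal E/\mathcal Ee\mathcal E=\mathcal A/I.$$
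It follows that $\mathcal Ee\mathcal E\otimes^L_{\mathcal E}\mathcal A/I=0$. Hence restriction $D^b(\mathcal A/I)\to D^b(\mathcal E)$ is fully faithful. Its image is the kernel of $M\mapsto Me$. The latter functor has the fully faithful left adjoint $-\otimes_{\mathcal B}e\mathcal E$, which preserves bounded complexes. Thus
$$D^b(\mathcal E)=\langle D^b(\mathcal A/I),D^b(\mathcal B)\rangle .$$
By Lemma 1 and (F3), $\mathcal E$ is good.

The functor $M\mapsto M(1-e)$ identifies $\operatorname{coh}\mathcal A$ with the Serre quotient of $\operatorname{coh}\mathcal E$ by $\operatorname{coh}(\mathcal E/\mathcal E(1-e)\mathcal E)$. By [Mi, Thm. 3.2], $D^b(\mathcal A)$ is the quotient of $D^b(\mathcal E)$ by the complexes with cohomology in this Serre subcategory. These are generated by one object, by Lemma 1(1). Apply (F2). ∎

The next lemma lets alterations replace resolutions.

**Lemma 4.** *Let $Y\subset\mathbb P^n_X$ be a closed subscheme such that $f:Y\to X$ is surjective. Then $f_*D^b(\mathcal A_Y)$ generates $D^b(\mathcal A)$. If $\mathcal A_Y$ is good, so is $\mathcal A$.*

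*Proof.* Write $h:\mathbb P=\mathbb P^n_X\to X$. Choose a perfect complex $K_0$ on $\mathbb P$ with support $Y$, and put
$$K=\bigoplus_{i=0}^nK_0(i),\qquad Q=h_*K.$$
The complex $Q$ is perfect. It has full support: $K_0$ is nonzero on every fibre of $h$, and $n+1$ consecutive line bundles generate on projective space.

The bimodule complex $\mathcal A_{\mathbb P}\otimes K$ is bounded, coherent and supported on $Y$. By Artin–Rees, it is quasi-isomorphic to a bounded complex $K'$ of coherent bimodules on some infinitesimal neighbourhood $Y_m$ of $Y$. Define
$$s:D^b(\mathcal A)\to D^b(\mathcal A_{Y_m}),\qquad s(F)=h^*F\otimes^L_{\mathcal A_{\mathbb P}}K'.$$
This does take values in bounded coherent complexes, because the underlying $\mathcal A_{\mathbb P}$-complex of $s(F)$ is $h^*F\otimes K$. By the projection formula, $s$ followed by pushforward to $X$ is the functor $-\otimes Q$.

Suppose $\mathcal A_Y$ is good. Then $\mathcal A_{Y_m}$ is good by Lemma 3. Consider the perfect complexes $Q'$ for which $-\otimes Q'$ factors through an hfp category. By Lemmas 1 and 2, they form a thick tensor ideal. It contains $Q$, so it contains $\mathcal O_X$ by (T2). Thus $D^b(\mathcal A)$ is a retract of an hfp category, and is hfp.

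For generation, consider instead those $Q'$ for which $D^b(\mathcal A)\otimes Q'$ lies in the thick subcategory generated by $f_*D^b(\mathcal A_Y)$. They also form a thick tensor ideal containing $Q$, hence $\mathcal O_X$. ∎

*Proof of Theorem D.* Induct on $\dim X$, starting with the empty scheme.

For each reduced irreducible component of $X$, choose a finite extension $L$ of its function field such that $\mathcal A_L/\mathrm{rad}=\prod_j\operatorname{End}_L(V_j)$. Extend the $V_j$ to coherent modules over the pullback of $\mathcal A$ to the normalization in $L$. After a blow-up, these modules become locally free modulo torsion. Now take an alteration as in (A1).

The disjoint union of these alterations is quasi-projective, and is proper and surjective over $X$. By Lemma 4, it suffices to treat $\mathcal A_Y$ in the following situation. The variety $Y$ is connected and open in a smooth projective variety, $\dim Y\le\dim X$, and there is a homomorphism
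$$\varphi:\mathcal A_Y\to\mathcal B=\prod_j\mathcal End(\mathcal V_j),$$
with $\mathcal V_j$ vector bundles, which at the generic point is surjective with nilpotent kernel.

By (F1), (F2) and Morita invariance, $\mathcal B$ is good. Put $N=\ker\varphi$. Choose $m\ge1$ and a nonzero ideal $\mathfrak a\subset\mathcal O_Y$ with
$$\mathfrak a\mathcal B\subset\operatorname{im}\varphi,\qquad \mathfrak aN^m=0.$$
All coherent algebras on $V(\mathfrak a)$ are good by induction. Lemma 3(2), with $I=\mathfrak a\mathcal B$, shows that $\mathcal A_Y/N$ is good. Hence $\mathcal A_Y/N^m$ is good. Lemma 3(1), applied to $N^m$ and $\mathfrak a\mathcal A_Y$, shows that $\mathcal A_Y$ is good. ∎

## 4. Finite cell rings and directed categories

Fix a cofibrant dg algebra $\Lambda$. Let $\mathcal P$ be a thick subcategory of perfect $\Lambda$-bimodules such that:

- $\mathcal P$ contains $\Lambda$ and is closed under $\otimes_\Lambda$;
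- each object of $\mathcal P$ is perfect as a left module and as a right module.

Let $\mathcal M$ be the localizing subcategory generated by $\mathcal P$. It is also closed under $\otimes_\Lambda$.

A *$\Lambda$-ring* is a dg algebra with a homomorphism from $\Lambda$. All colimits of $\Lambda$-rings are homotopy colimits. Write $T(P)$ for the tensor algebra of $P$ over $\Lambda$. A *cell attachment* is a pushout of the augmentation $T(P)\to\Lambda$, with $P\in\mathcal P$. A map is *finite* if it is a finite composite of cell attachments. A $\Lambda$-ring $A$ is a *finite cell ring* if $\Lambda\to A$ is finite.

**Proposition 5.** *Let $B$ be a $\Lambda$-ring such that:*

1. *$\Lambda$ and $B$ are hfp;*
2. *$B\in\mathcal M$;*
3. *the diagonal $B$-bimodule is obtained from bimodules $B\otimes_\Lambda P\otimes_\Lambda B$, with $P\in\mathcal P$, by finitely many cones, without taking summands.*

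*Then $B$ is a finite cell ring.*

*Proof.* **Step 1: finite cell rings are closed under finite colimits.** Finite maps are stable under pushout and composition. The codiagonal of $T(P)\to\Lambda$ is
$$\Lambda\sqcup_{T(P)}\Lambda=T(P[1])\to\Lambda,$$
which is finite. The codiagonal of a composite $A_0\to A_1\to A_2$ factors as
$$A_2\sqcup_{A_0}A_2\to A_2\sqcup_{A_1}A_2\to A_2,$$
where the first map is a pushout of the codiagonal of $A_0\to A_1$. So every finite map has finite codiagonal.

The coequalizer of two maps $A\rightrightarrows A'$ is $A'\sqcup_{A\sqcup A}A$. Thus finite cell rings are closed under coequalizers. They are also closed under finite coproducts.

**Step 2: $B$ is a retract of a finite cell ring.** Finite cell rings are compact $\Lambda$-rings. By Step 1, their filtered colimits form a full subcategory closed under all colimits. It contains $T(P)$ for $P\in\mathcal P$, hence $T(M)$ for $M\in\mathcal M$. By (2) and the bar resolution $B=|T^{\bullet+1}B|$, it contains $B$.

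The space of $\Lambda$-ring maps from $B$ is a fibre of $\operatorname{Map}(B,-)\to\operatorname{Map}(\Lambda,-)$. So (1) implies that $B$ is a compact $\Lambda$-ring. We obtain a finite cell ring $A$ and maps $B\xrightarrow{s}A\xrightarrow{r}B$ with $rs\simeq\mathrm{id}$.

**Step 3: the mapping torus.** The coequalizers of $(\mathrm{id}_A,sr)$ and $(\mathrm{id}_B,rs)$ are equivalent. Indeed, a map from either one to $A'$ amounts to maps $a:A\to A'$ and $b:B\to A'$ with homotopies $a\simeq br$ and $b\simeq as$. By Step 1,
$$B\otimes S^1:=\operatorname{coeq}(\mathrm{id}_B,\mathrm{id}_B)$$
is therefore a finite cell ring.

The functor $-\otimes S^1$ is left adjoint to
$$A'\mapsto(A')^{S^1}=A'\otimes k[\xi]/(\xi^2),\qquad|\xi|=1.$$
Take $B$ cofibrant over $\Lambda$, and let $\Omega$ be the kernel of $B\otimes_\Lambda B\to B$. A map $B\to A'\otimes k[\xi]/(\xi^2)$ consists of a map $B\to A'$ and a derivation over $\Lambda$ with values in $A'[-1]$. Such a derivation is a bimodule map $\Omega[1]\to A'$. Deriving this Quillen adjunction gives
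$$B\otimes S^1\simeq T_B(\Omega[1]).$$

**Step 4: removing $\Omega[1]$.** By (3), $\Omega[1]$ is a finite extension of bimodules $B\otimes_\Lambda P\otimes_\Lambda B$. So it can be reduced to zero by finitely many operations
$$M\mapsto M'=\operatorname{cone}(B\otimes_\Lambda P\otimes_\Lambda B\to M).$$
For each operation, $T_B(M')=T_B(M)\sqcup_{T(P)}\Lambda$. Hence $T_B(\Omega[1])\to T_B(0)=B$ is finite, and $B$ is a finite cell ring. ∎

**Proposition 6.** *Let $B$ be a finite cell ring. There are a dg category $C$ with objects $0,\dots,N$ and a dg functor $q:C\to B$ such that:*

1. *$C(i,i)=\Lambda$, and $q$ restricts to the structure map on it;*
2. *$C(i,j)\in\mathcal P$ for $i<j$, and $C(i,j)=0$ for $i>j$;*
3. *extension of scalars $q^*:D(C)\to D(B)$ is the quotient by a localizing subcategory generated by finitely many perfect modules.*

*Proof.* Represent $B$ by the tensor algebra on $P_1\oplus\dots\oplus P_m$, where the $P_a\in\mathcal P$ are cofibrant bimodules. Its differential is $d_0+d_1$. Here $d_0$ is the internal differential, and the attaching map $d_1|_{P_a}$ takes values in the algebra generated by $P_1,\dots,P_{a-1}$.

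We choose this model inductively, together with weights $w_a\ge1$ for the $P_a$. Since $P_a$ is compact, its attaching map can be represented by a map into words of bounded weight. Choose $w_a$ larger than that bound. Then $d_1$ strictly lowers weight.

Let $F_n\subset B$ be spanned by the words of weight at most $n$. Then $F_n\in\mathcal P$, $F_0=\Lambda$, and $F_n=0$ for $n<0$. The associated graded algebra is the tensor algebra with differential $d_0$.

Put $N=\max(1,w_1,\dots,w_m)$ and define
$$C(i,j)=F_{j-i},\qquad0\le i,j\le N.$$
Composition is multiplication, and $q$ is given by the inclusions. This gives (1) and (2).

For $n\ge0$, define a right $C$-module $L_n$ by $L_n(i)=F_{n-i}$. It is representable for $n\le N$. The union of the $L_n$ is $q_*B$, the restriction of $B$ to $C$. Put $\bar L_n=L_n/L_{n-1}$. Let $\mathcal S$ be the localizing subcategory generated by the perfect modules $\bar L_1,\dots,\bar L_N$. For $1\le n\le N$, the functor $q^*$ takes $L_{n-1}\to L_n$ to the identity of $B$. Hence it kills $\mathcal S$.

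For $n>N$, all words occurring in $\bar L_n$ are nonempty. Splitting off the first letter gives an isomorphism of right dg modules
$$\bar L_n=\bigoplus_aP_a\otimes_\Lambda\bar L_{n-w_a}.$$
Here $1\le n-w_a<n$, and $P_a$ is cofibrant and perfect as a right $\Lambda$-module. By induction, $\bar L_n\in\mathcal S$ for all $n\ge1$.

So the cone of the unit $L_j\to q_*q^*L_j=q_*B$ lies in $\mathcal S$ for $0\le j\le N$. Both functors preserve colimits, so the same holds for the unit on every $C$-module. Therefore $\ker q^*=\mathcal S$. The triangle identities now show that the counit is invertible on $B=q^*L_0$, hence everywhere. This proves (3). ∎

## 5. Proof of Theorem B(1) and B(2)

### Sufficiency

Assume $o_S(\mathcal A)=0$. Absorbing signs into shifts, write
$$[\delta]=\sum_{i=1}^r[W_i'*W_i],$$
using smooth varieties $Y_i$ that are proper over $S$.

**Step 1: choice of $\Lambda$ and $B$.** By (A1), there is a smooth quasi-projective $Y_0$ with a proper surjection to $X$. Let $W_0$ be a generator of $D^b(\mathcal A_{Y_0})$, placed on the graph in $Y_0\times_SX$. Its pushforward to $X$ generates $D^b(\mathcal A)$ by Lemma 4. If $S=\operatorname{Spec}k$, we may instead take $Y_0=\operatorname{Spec}k$ and let $W_0$ be a generator of $D^b(\mathcal A)$.

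Put
$$Y=Y_0\sqcup\bigsqcup_{i=1}^r(Y_i\sqcup Y_i).$$
Define $W\in D^b(\mathcal A_{Y\times_SX})$ to be $W_0$ over $Y_0$, $\mathbb DW_i'$ over the first copy of $Y_i$, and $W_i$ over the second. The image of
$$\Phi:\operatorname{Perf}Y\to D^b(\mathcal A),\qquad\Phi(E)=\mathrm{pr}_{X*}(\mathrm{pr}_Y^*E\otimes W),$$
generates $D^b(\mathcal A)$. Choose a generator $E_0$ of $\operatorname{Perf}Y$, and consider
$$\Lambda=\operatorname{REnd}(E_0)\longrightarrow B=\operatorname{REnd}(\Phi E_0).$$
Then $\operatorname{Perf}\Lambda=\operatorname{Perf}Y$ and $\operatorname{Perf}B=D^b(\mathcal A)$. Both algebras are hfp by Theorem D.

**Step 2: bimodules as kernels.** Identify $\operatorname{Perf}(Y)^{op}\otimes\operatorname{Perf}(Y)$ with $\operatorname{Perf}(Y\times Y)$ by $(E,E')\mapsto E^\vee\boxtimes E'$. A $\Lambda$-bimodule is then an exact functor $\operatorname{Perf}(Y\times Y)\to D(k)$. Each such functor is $R\Gamma(P\otimes-)$ for a unique $P\in D(Y\times Y)$. Under this identification, $\otimes_\Lambda$ is convolution and $\Lambda$ is $\mathcal O_\Delta$.

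Let $\mathcal P$ consist of the perfect complexes supported on $R=Y\times_SY$. The relation $R$ is transitive, both projections $R\to Y$ are proper, and $Y$ is smooth. So $\mathcal P$ satisfies the assumptions of §4. The category $\mathcal M$ consists of all complexes supported on $R$.

By Lemma 1, $B$-bimodules are exact functors $D^b(\mathcal A^e)\to D(k)$, and the diagonal bimodule is $\operatorname{RHom}(\delta,-)$. By Grothendieck duality, $\Phi^{op}\otimes\Phi$ is the integral transform
$$\Psi:\operatorname{Perf}(Y\times Y)\to D^b(\mathcal A^e)$$
with kernel $\mathbb DW\boxtimes W$. It is $\operatorname{Perf}(S\times S)$-linear, its image generates, and $\Psi(\mathcal P)\subset\mathcal T_S$. Extension of scalars preserves corepresentable functors, so
$$B\otimes_\Lambda P\otimes_\Lambda B=\operatorname{RHom}(\Psi(P^\vee),-)\qquad(P\in\mathcal P).\tag{$*$}$$

**Step 3: the hypotheses of Proposition 5.** We first claim that every $M\in\mathcal T_S$ is a summand of $M\otimes K$, for some $K\in\operatorname{Perf}(S\times S)$ supported on the diagonal.

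The local cohomology of $\mathcal O_{S\times S}$ along the diagonal is a filtered colimit of such complexes $K_\alpha$. Since $R\mathcal Hom(M,M)$ is supported on $X\times_SX$,
$$\operatorname{colim}\operatorname{RHom}(M,M\otimes K_\alpha)=\operatorname{RHom}(M,M).$$
Lifting the identity proves the claim.

Apply the claim to $\delta$. The $\Lambda$-bimodule $B=\operatorname{RHom}(\delta,\Psi-)$ is then a summand of
$$\operatorname{RHom}(\delta\otimes K,\Psi-)=\operatorname{RHom}(\delta,\Psi(K^\vee\otimes-)).$$
The kernel of this bimodule is $B\otimes K^\vee$, which is supported on $R$. Thus $B\in\mathcal M$.

The claim also shows that $\Psi(\mathcal P)$ generates $\mathcal T_S$. Indeed, $M\otimes K$ lies in the thick subcategory generated by $\Psi(\operatorname{Perf}(Y\times Y)\otimes K)$.

Finally, $W_i'*W_i$ is the image under $\Psi$ of the structure sheaf of the diagonal in the product of the two copies of $Y_i$. So $[\delta]\in\Psi(K_0(\mathcal P))$. By (T1), $\delta$ is obtained from $\Psi(\mathcal P)$ by finitely many cones. By $(*)$, this is hypothesis (3) of Proposition 5.

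Hence $B$ is a finite cell ring.

**Step 4: the resolution.** Take $q:C\to B$ from Proposition 6. A directed dg category with smooth diagonal entries and right perfect off-diagonal entries is smooth, and it is proper if its diagonal entries are [DD1, Prop. 4.5]. Thus $C$ is smooth, and proper if $S$ is proper. Directedness also gives
$$\operatorname{Perf}C=\langle\operatorname{Perf}Y,\dots,\operatorname{Perf}Y\rangle .$$

The inclusion $\operatorname{Perf}\mathcal A\subset D^b(\mathcal A)$ extends to a fully faithful functor
$$\iota:D(\mathcal A)\to\operatorname{Ind}D^b(\mathcal A)=D(B).$$
Its right adjoint $\rho$ preserves colimits and restricts to the inclusion on $D^b(\mathcal A)$. Put $\pi_*=\rho q^*$. This functor preserves direct sums and takes $\operatorname{Perf}C$ to $D^b(\mathcal A)$. By Proposition 6(3) and Neeman's localization theorem [Ne], the induced functor $\operatorname{Perf}C\to D^b(\mathcal A)$ is a quotient by one object, up to summands.

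It remains to show that $\pi_*$ has a fully faithful left adjoint. The objects $G\otimes\mathcal A$, with $G\in\operatorname{Perf}X$, compactly generate $D(\mathcal A)$. For each $G$ there is a left $C$-module $M_G$ with
$$\operatorname{RHom}(G\otimes\mathcal A,\pi_*-)=-\otimes_CM_G.$$
At each vertex of $C$, the left $\Lambda$-module $M_G(i)$ corresponds to the functor
$$E\mapsto R\Gamma\bigl(Y,E\otimes\mathrm{pr}_{Y*}(\mathrm{pr}_X^*G^\vee\otimes W)\bigr).$$
It is perfect, because $Y\times_SX\to Y$ is proper and $Y$ is smooth.

Any left $C$-module $M$ with perfect entries is perfect. To see this, take the least $i$ with $M(i)\not\simeq0$. The cone of $C(i,-)\otimes_\Lambda M(i)\to M$ has perfect entries and vanishes at all vertices up to $i$. Now induct.

So each $M_G$ is perfect, and $-\otimes_CM_G$ preserves limits. Therefore $\pi_*$ preserves limits and has a left adjoint $\pi^*$.

Taking left adjoints in $\pi_*q_*=\rho$ gives $q^*\pi^*=\iota$. The image of $\pi^*$ is left orthogonal to $\ker q^*$, because $\pi_*$ kills that kernel. A quotient functor is fully faithful on the left orthogonal of its kernel. Since $\iota$ is fully faithful, so is $\pi^*$. This proves B(1). ∎

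The construction shows that the semiorthogonal components can be chosen among $\operatorname{Perf}Y_0,\dots,\operatorname{Perf}Y_r$.

### Necessity

Let $X$ be proper, and let $C$ be a proper strongly geometric resolution with components $\operatorname{Perf}Y_i$. The $Y_i$ are proper, because these categories are [Or, Prop. 3.30]. The functor $\pi^*$ embeds $\operatorname{Perf}\mathcal A$ in $\operatorname{Perf}C$.

Restriction of right modules along this embedding is $\pi_*$. Let $\mathsf S$ be the Serre functor of $\operatorname{Perf}C$. The identity
$$\operatorname{RHom}(c,\pi^*G)=\operatorname{RHom}(G,\pi_*\mathsf Sc)^*$$
shows that restriction of perfect left modules is
$$\pi'_*=\mathbb D\pi_*\mathsf S:(\operatorname{Perf}C)^{op}\to D^b(\mathcal A^{op}).$$
So restriction of perfect bimodules is $\pi'_*\otimes\pi_*$, with values in $D^b(\mathcal A^e)$. The diagonal bimodule of $C$ is perfect, and it restricts to $\delta$ because $\pi^*$ is fully faithful.

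By the semiorthogonal decomposition, the diagonal of $C$ is a finite extension of objects
$$Q_i\in\operatorname{Perf}(Y_i)^{op}\otimes\operatorname{Perf}C.$$
By Lemma 1(2), $W_i=(\mathrm{id}\otimes\pi_*)Q_i$ is an object of $D^b(\mathcal A_{Y_i\times X})$. By (F1) and Lemma 1(2), the restriction of $\pi'_*$ to $\operatorname{Perf}(Y_i)^{op}$ is given by a kernel $W_i'\in D^b(\mathcal A^{op}_{X\times Y_i})$. Therefore $[\delta]=\sum_i[W_i'*W_i]$. This proves B(2). ∎

## 6. The obstruction

### Proof of Theorem B(3)

The natural map $K_0(\mathcal T_X)\to K_0(\mathcal T_S)$ takes $H_X$ into $H_S$, so we may take $S=X$. By dévissage, $K_0(\mathcal T_X)$ is the Grothendieck group of coherent $\mathcal A^{op}\otimes_{\mathcal O_X}\mathcal A$-modules. For $f:Y\to X$, the cohomology sheaves of $W'*W$ are the bimodules $R^if_*(W'\otimes^L_{\mathcal O_Y}W)$.

Fix a prime $\ell\ne p$. We show that every coherent bimodule $M$ has a multiple of its class, prime to $\ell$, in $H_X$. Since $\ell$ is arbitrary, every element of $K_0(\mathcal T_X)/H_X$ will then have $p$-power order.

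Induct on the dimension of the support. By dévissage, we may assume that $M$ is a sheaf on an integral closed subscheme $Z$ with function field $K$, and that $M_K$ is a simple bimodule.

The two actions of $\mathcal A_K$ generate a simple subalgebra $\Sigma\subset\operatorname{End}_K(M_K)$. Let $L$ be its centre. Let $A_1$ be the subalgebra generated by $L$ and the left action, and $A_2$ the one generated by $L$ and the right action. They commute and generate $\Sigma$.

The radical of $A_i$ generates a nilpotent ideal of $\Sigma$, so it is zero. The centre of $A_i$ is central in $\Sigma$, so it equals $L$. Thus $A_1$ and $A_2$ are central simple over $L$, and $\Sigma=A_1\otimes_LA_2$.

Let $V$ be the product over $L$ of their Brauer–Severi varieties. Then $R\Gamma(V,\mathcal O_V)=L$, and $A_i\otimes_L\mathcal O_V=\mathcal End(\mathcal W_i)$ for vector bundles $\mathcal W_i$. Morita theory gives a vector bundle $\mathcal N$ and a bimodule isomorphism
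$$M_K\otimes_L\mathcal O_V\simeq\mathcal W_1\otimes\mathcal W_2\otimes\mathcal N.$$

Choose an integral model of $V$ that is projective over $Z$. By (A2), it has a smooth quasi-projective alteration $Y$ of degree $d$ prime to $\ell$. Let $g:Y_K\to V$ be the map of generic fibres.

The scheme $V$ is regular and projective over a field, so classes of rank zero in $K_0(V)$ are nilpotent. The class $[Rg_*\mathcal O]$ has rank $d$. Hence there are $U\in\operatorname{Perf}V$ and $t\ge1$ with
$$[U]\cdot[Rg_*\mathcal O]=d^t.$$

Extend $g^*\mathcal W_1$ to an object $W'\in D^b(\mathcal A_Y^{op})$. Extend $g^*(\mathcal W_2\otimes\mathcal N\otimes U)$ to an object $W\in D^b(\mathcal A_Y)$. Then $W'*W$ is supported on $Z$. By the projection formula, its class at the generic point is $d^t[M_K]$. Therefore $d^t[M]-[W'*W]$ is a combination of classes with smaller-dimensional support. The induction hypothesis completes the proof. ∎

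Only quasi-projective varieties $Y$ were used in this argument.

### Proof of Theorem A

Choose a power $n$ of $p$ such that $n[\delta]$ is a sum of convolution classes over smooth quasi-projective varieties proper over $X$. Put $\mathcal A'=\mathcal A[\varepsilon]/(\varepsilon^n)$.

The diagonal bimodule of $\mathcal A'$ is filtered by powers of $\varepsilon$. Its $n$ graded pieces are copies of $\delta$, viewed as bimodules through $\mathcal A'\to\mathcal A$. Restriction of scalars preserves convolutions. Hence $o_X(\mathcal A')=0$, and Theorem B(1) gives the resolution.

If $X$ is proper, all varieties used are projective. By Orlov's gluing theorem [Or, Thm. 4.15], a proper dg category with a semiorthogonal decomposition into derived categories of smooth projective varieties embeds in the derived category of a single smooth projective variety. This gives the last assertion. ∎

### Proof of Corollary C

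For $\mathcal A=\mathcal O_X$, the subgroup $H_X\subset G_0(X)$ is generated by proper pushforwards from smooth varieties.

**(1)** Induction on the dimension of supports shows that every element of $G_0(X)/H_X$ has order prime to $p$. By B(3), $o_X(\mathcal O_X)=0$.

**(2)** Varieties of dimension at most three have resolutions [CP]. By induction, $H_X$ therefore contains every class supported in dimension at most three. It also contains $[Rf_*\mathcal O_Y]$, and hence $[\mathcal O_X]$.

**(3)** Take $S=\operatorname{Spec}k$. The hypothesis means that there are closed subsets
$$X=X_0\supset X_1\supset\dots\supset X_r=\varnothing,$$
taken with reduced structure, such that each $U_j=X_j\setminus X_{j+1}$ is open in a smooth proper variety $Y_j$.

Let $M$ be a coherent sheaf on $X_j\times X$. Extend $M|_{U_j\times X}$ to a coherent sheaf $W$ on $Y_j\times X$. Let $W'$ be the structure sheaf of the closure of the diagonal copy of $U_j$ in $X_j\times Y_j$. Then $W'*W$ agrees with $M$ on $U_j\times X$. So their classes differ by a class supported on $X_{j+1}\times X$. Induction and dévissage give $H_S=G_0(X\times X)$.

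Every scheme of dimension at most three has such a stratification, by [CP]. A fourfold birational to a smooth proper variety shares a dense open subset with it, so it has one too.

Let $X$ be a normal proper fivefold birational to a smooth proper $Y$. Take $U_0$ to be the largest open subset on which $X\dashrightarrow Y$ is an open immersion. Each prime divisor in $X\setminus U_0$ defines a divisorial valuation whose centre on $Y$ has codimension at least two. By Abhyankar's theorem [Ko, VI.1.2], the divisor is ruled. It is thus birational to the product of $\mathbb P^1$ and a threefold, hence to a smooth proper fourfold. This gives the required stratification.

**(4)** Each orbit $U$ is isomorphic to $\mathbb A^a\times\mathbb G_m^b$ [Ro]. So pullback $G_0(X)\to G_0(U\times X)$ is surjective. Induction over the orbits shows that $G_0(X\times X)$ is generated by external products. These are the convolutions over $Y=\operatorname{Spec}k$. In §5 we may therefore take all of $Y_0,\dots,Y_r$ equal to $\operatorname{Spec}k$, and then $\operatorname{Perf}C$ has a full exceptional collection. ∎

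## References

- **[BDG]** I. Burban, Yu. Drozd, V. Gavran, *Non-commutative schemes and categorical resolutions*, MPIM preprint 2014-6.
- **[CP]** V. Cossart, O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra 529 (2019).
- **[DD1]** T. De Deyn, *Categorical resolutions of filtered schemes*, arXiv:2309.08330.
- **[DD2]** T. De Deyn, *A stacky resolution of singularities for orders by Azumaya algebras*, arXiv:2606.05137.
- **[dJ]** A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- **[Ef1]** A. Efimov, *Homotopy finiteness of some DG categories from algebraic geometry*, J. Eur. Math. Soc. 22 (2020); arXiv:1308.0135.
- **[Ef2]** A. Efimov, *Smooth compactifications in derived non-commutative geometry*, Proc. 8th European Congress of Mathematics, EMS Press, 2023.
- **[ELS]** A. Elagin, V. Lunts, O. Schnürer, *Smoothness of derived categories of algebras*, Mosc. Math. J. 20 (2020).
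- **[FIOS]** E. Faber, C. Ingalls, S. Okawa, M. Satriano, *On stacky surfaces and noncommutative surfaces*, Trans. Amer. Math. Soc. (accepted 2024).
- **[IT]** L. Illusie, M. Temkin, Exposé X in *Travaux de Gabber*, Astérisque 363–364 (2014).
- **[KL]** A. Kuznetsov, V. Lunts, *Categorical resolutions of irrational singularities*, Int. Math. Res. Not. (2015); arXiv:1212.6170.
- **[Ko]** J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- **[LS]** V. Lunts, O. Schnürer, *Smoothness of equivariant derived categories*, Proc. Lond. Math. Soc. 108 (2014).
- **[Lu]** V. Lunts, *Categorical resolution of singularities*, J. Algebra 323 (2010).
- **[Ma]** M. Mather, *Counting homotopy types of manifolds*, Topology 4 (1965).
- **[Mi]** J. Miyachi, *Localization of triangulated categories and derived categories*, J. Algebra 141 (1991).
- **[Ne]** A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. ÉNS 25 (1992).
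- **[Or]** D. Orlov, *Smooth and proper noncommutative schemes and gluing of DG categories*, Adv. Math. 302 (2016).
- **[Ro]** M. Rosenlicht, *Questions of rationality for solvable algebraic groups over nonperfect fields*, Ann. Mat. Pura Appl. 61 (1963).
- **[Th]** R. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).
- **[TV]** B. Toën, M. Vaquié, *Moduli of objects in dg-categories*, Ann. Sci. ÉNS 40 (2007).
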